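\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Whitney embeddings of Poisson manifolds}
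\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whitney's theorem places every $n$-dimensional manifold in a Euclidean space whose dimension is linear in $n$. For Poisson brackets, the embedding problem has been studied mainly for singular reduced spaces, where local obstructions appear. We solve it for smooth Poisson manifolds. Every Poisson manifold of dimension $n$ is a properly embedded Poisson submanifold of a Poisson structure on $\R^{n^2+n+1}$, and every Poisson structure on a compact submanifold of codimension at least $n^2$ extends to the ambient manifold with compact support. Quadratic growth cannot be avoided: there are symplectic manifolds that require dimension $n^2/8-O(n)$, and complex projective ones that require $n^2/32-O(n)$. In contrast, a Poisson manifold is a Poisson transversal in a Euclidean space if and only if it is stably complex, and dimension at most $2n+4$ then suffices.
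\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A recurring theme in differential geometry is the comparison between \emph{intrinsic} structures, defined on abstract manifolds, and \emph{extrinsic} ones, inherited from a Euclidean space. Whitney \cite{Whitney} showed that the two points of view agree for smooth manifolds, and Nash \cite{Nash} did the same for Riemannian manifolds. The cost is different in the two cases. A manifold of dimension $n$ fits in $\R^{2n+1}$, whereas a general metric needs a number of coordinates that is quadratic in $n$ \cite{GromovRokhlin}.

In Poisson geometry, the extrinsic point of view is familiar from mechanics. A reduced phase space is usually presented by a redundant list of coordinates, their Poisson brackets, and a set of constraints preserved by all Hamiltonian flows. The angular momentum sphere in $\mathfrak{so}(3)^*\cong\R^3$ is the basic example. The brackets of the coordinates always satisfy the Jacobi identity on the constraint set, and one would like to choose them so that it holds everywhere. The phase space is then a Poisson submanifold of a Poisson structure on $\R^N$.

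For singular reduced spaces, this embedding problem goes back to Cushman and Weinstein; see \cite{LMS,McMillan}. Egilsson \cite{Egilsson}, Davis \cite{Davis} and McMillan \cite{McMillan} found obstructions to extending the bracket near singular points. On a smooth Poisson manifold there is no local obstruction, but two global difficulties remain. First, a Poisson structure on a submanifold need not extend to a tubular neighbourhood, since local extensions cannot be glued by a partition of unity. Second, a Poisson structure on an open set cannot simply be cut off, since multiplication by a bump function usually destroys the Jacobi identity. The second difficulty is the subject of the extension problem of Cavalcanti and M\u{a}rcu\c{t} \cite{CavalcantiMarcut}, who overcome it for several classes of Poisson structures.

These considerations lead to the following questions, which to our knowledge have not been answered before.
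\begin{enumerate}
\item Is every Poisson manifold a Poisson submanifold of a Poisson structure on a Euclidean space?
\item If so, how does the required dimension grow? In particular, is it linear, as in Whitney's theorem?
\item What changes if Poisson submanifolds are replaced by Poisson transversals?
\end{enumerate}
We take them in order. All structures are of class $C^\infty$, and manifolds have no boundary unless stated otherwise. We assume that $n\geq2$, since Poisson structures vanish in lower dimensions.

\begin{introtheorem}\label{thmA}
Let $(M,\pi)$ be a Poisson manifold of dimension $n$. There are a Poisson structure on $\R^{n^2+n+1}$ and a proper embedding $M\hookrightarrow\R^{n^2+n+1}$ which make $(M,\pi)$ a Poisson submanifold.
\end{introtheorem}

No compactness, orientability, regularity or integrability is assumed. When $M$ is compact, both the ambient manifold and the embedding can be prescribed.

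\begin{introtheorem}\label{thmB}
Let $M$ be a compact $n$-dimensional submanifold of a manifold $X$, of codimension at least $n^2$. Every Poisson structure on $M$ extends to a Poisson structure on $X$ for which $M$ is a Poisson submanifold. The extension can be chosen with compact support in any given neighbourhood of $M$.
\end{introtheorem}

The local model in both theorems is classical. Given a principal $K$-bundle $P\to M$ with a connection, minimal coupling produces a Poisson structure near the zero section of the coadjoint bundle $P\times_K\kk^*$. It is due to Sternberg \cite{Sternberg} and Weinstein \cite{Weinstein} over a symplectic base. It was developed into a model around symplectic leaves by Vorobjev \cite{Vorobjev}, and around Poisson submanifolds by Fernandes and M\u{a}rcu\c{t} \cite{FernandesMarcut}. To use it, one must recognize the normal bundle as a coadjoint bundle. This is a nonlinear problem, because the structure group needed to describe a vector bundle contributes its own Lie algebra to the normal directions. We show that it reduces to the equation $z+z^2=\xi$ in real $K$-theory, and deduce that \emph{every} vector bundle of rank at least $n^2$ over $M$ is a coadjoint bundle (Theorem \ref{thm:coadjoint}).

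We next turn to the second question. The quadratic dimensions above turn out to be forced by the geometry.

\begin{introtheorem}\label{thmC}
For every $j\geq16$, there are a symplectic manifold of dimension $4j+4$ and a complex projective manifold of real dimension $8j$, with its K\"ahler form, each of which has codimension at least $j(2j+1)$ whenever it is embedded as a Poisson submanifold of a Poisson structure on $\R^N$.
\end{introtheorem}

Let $e(n)$ be the least $N$ such that every $n$-dimensional Poisson manifold is a Poisson submanifold of some Poisson structure on $\R^N$, and define $e_c(n)$ in the same way using only compact Poisson manifolds. The three theorems give
\begin{equation}\label{eq:bounds}
\frac{(n-7)^2}{8}\leq e(n)\leq n^2+n+1,
\qquad
\frac{(n-7)^2}{32}\leq e_c(n)\leq n^2+n
\qquad(n\geq128).
\end{equation}
The order of growth is therefore exactly quadratic. We do not determine the leading constants. Unlike the lower bound for metrics, which is local, Theorem \ref{thmC} is topological. The conormal bundle of a symplectic leaf is a bundle of Lie algebras, so its rank bounds the dimension of a holonomy group. That group must be large if a Pontryagin class of high degree is nonzero on a sphere.

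For Poisson transversals the answers are different: there is an obstruction, but the dimension is linear. Recall that $M$ is \emph{stably complex} if $TM\oplus\R^a$ admits a complex structure for some $a$.

\begin{introtheorem}\label{thmD}
A Poisson manifold $(M,\pi)$ of dimension $n$ embeds as a Poisson transversal of a Poisson structure on some $\R^N$ if and only if $M$ is stably complex. In that case, there is a proper such embedding with $N\leq2n+4$.
\end{introtheorem}

Here the local model is that of Frejlich and M\u{a}rcu\c{t} \cite{FrejlichMarcut}. In Theorems \ref{thmA} and \ref{thmD}, the passage from the local model to all of Euclidean space rests on an elementary construction, which avoids cutting off at the boundary of the tubular neighbourhood (Lemma \ref{lem:open}).

\subsection*{Organization of the paper}
The two local models are derived in \S\ref{sec:models}, in the language of Dirac structures. In \S\ref{sec:bundles}, we realize vector bundles of large rank as coadjoint bundles. These results are combined in \S\ref{sec:embedding} to prove Theorems \ref{thmA}, \ref{thmB} and \ref{thmD}. The lower bounds of Theorem \ref{thmC} occupy \S\ref{sec:lower}.

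\section{Local Poisson models}\label{sec:models}

This section describes Poisson structures near the zero sections of coadjoint bundles and of symplectic vector bundles. Both constructions are known \cite{FernandesMarcut,FrejlichMarcut}. We include a common proof, which gives the precise properties needed later.

\subsection{Preliminaries on Poisson submanifolds and Dirac structures}

For a Poisson structure $\pi$, we write $\pi^\sharp\alpha=\pi(\alpha,\cdot)$ and $X_f=\pi^\sharp df$, so that $X_fg=\{f,g\}$.

A submanifold $M$ of a Poisson manifold $(X,\Pi)$ is a \defn{Poisson submanifold} if all Hamiltonian vector fields are tangent to it. Equivalently, $\Pi|_M$ is a section $\pi$ of $\wedge^2TM$, which is then a Poisson structure on $M$. It is a \defn{Poisson transversal} if there is a splitting $TX|_M=TM\oplus\nu$ in which $\Pi|_M=\pi+w$, with $\pi\in\Gamma(\wedge^2TM)$ and with $w\in\Gamma(\wedge^2\nu)$ nondegenerate. Again, $\pi$ is a Poisson structure. When we say that $(M,\pi)$ embeds in one of these two ways, we mean that the induced structure is the given one.

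We use three standard facts about Dirac structures \cite{Courant,SeveraWeinstein}. If $q\colon Q\to(M,\pi)$ is a submersion, the graph of $\pi^\sharp$ pulls back to a Dirac structure on $Q$. The gauge transform of a Dirac structure by a closed $2$-form is a Dirac structure. Finally, a Dirac structure $L$ is the graph of a Poisson structure on the open set where $L\cap TQ=0$. Thus each closed $B\in\Omega^2(Q)$ defines a Dirac structure
\begin{equation}\label{eq:LB}
L_B:=\{(v,\,q^*\alpha+\iota_vB):q_*v=\pi^\sharp\alpha\}\subset TQ\oplus T^*Q,
\end{equation}
and a Poisson structure $\Pi_B$ on the open set $Q^\circ\subset Q$ where $L_B\cap TQ=0$.

\begin{lemma}\label{lem:thickening}
Let $z\in Q$, and set $V=\ker q_*|_z$ and $H=\ker B_z$. Suppose that $T_zQ=H\oplus V$. Then $z\in Q^\circ$, and $(\Pi_B)_z$ is the sum of the lift of $\pi_{q(z)}$ to $\wedge^2H$ and a nondegenerate element of $\wedge^2V$.
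\end{lemma}

\begin{proof}
The form $B_z$ is nondegenerate on $V$, and $q_*$ identifies $H$ with $T_{q(z)}M$. In the splitting $T_z^*Q=H^*\oplus V^*$, we have $q^*\alpha\in H^*$ and $\iota_vB\in V^*$. By \eqref{eq:LB}, $(L_B)_z$ is the direct sum of the graph of $\pi^\sharp$ in $H\oplus H^*$ and the graph of the isomorphism $V\to V^*$ defined by $B_z$.
\end{proof}

\subsection{Coadjoint bundles}

Let $K$ be a compact Lie group, not necessarily connected, with Lie algebra $\kk$. The \defn{coadjoint bundle} of a principal $K$-bundle $P\to M$ is $\ad^*P:=P\times_K\kk^*$. Fix an invariant inner product on $\kk^*$, and let $c\colon\ad^*P\to\R$ be the squared norm.

\begin{proposition}\label{prop:coupling}
Let $\pi$ be a Poisson structure on $M$. There is a Poisson structure on an open neighbourhood $U$ of the zero section of $\ad^*P$ such that:
\begin{enumerate}
\item $c$ is a Casimir function;
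\item the zero section is a Poisson submanifold, with induced structure $\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $Q=P\times\kk^*$, with projections $q\colon Q\to M$ and $\mu\colon Q\to\kk^*$. Choose a connection form $\theta\in\Omega^1(P,\kk)$ and let $B=d\langle\mu,\theta\rangle$. Along $\mu=0$, we have $B=\langle d\mu\wedge\theta\rangle$. Its kernel there is $\ker\theta\cap\ker d\mu$, which is complementary to $\ker q_*$. Hence $P\times\{0\}\subset Q^\circ$ by Lemma \ref{lem:thickening}.

The diagonal action of $K$ is free and preserves $q$ and $\langle\mu,\theta\rangle$. It therefore preserves $Q^\circ$ and $\Pi_B$, so $U:=Q^\circ/K$ is a Poisson manifold whose functions are the invariant functions on $Q^\circ$.

For $a\in\kk$, let $a_Q$ be the generator of the action. Invariance of $\langle\mu,\theta\rangle$ and Cartan's formula give $\iota_{a_Q}B=-d\langle\mu,a\rangle$. Since $q_*a_Q=0$, it follows from \eqref{eq:LB} that the Hamiltonian vector field of $\langle\mu,a\rangle$ is $-a_Q$. For every invariant function $F$, we obtain
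\[
X_F\langle\mu,a\rangle=a_QF=0.
\]
Thus $X_F$ annihilates $|\mu|^2$ and is tangent to $P\times\{0\}$. This proves (1), and shows that the zero section is a Poisson submanifold. Finally, Lemma \ref{lem:thickening} gives $\{q^*f,q^*g\}=q^*\{f,g\}$ along $P\times\{0\}$ for all $f,g\in C^\infty(M)$, so the induced structure is $\pi$.
\end{proof}

\subsection{Symplectic vector bundles}

The model for Poisson transversals requires no quotient.

\begin{proposition}\label{prop:transversal}
Let $(M,\pi)$ be a Poisson manifold and $q\colon(\nu,\sigma)\to M$ a symplectic vector bundle. There is a Poisson structure near the zero section of $\nu$ for which $(M,\pi)$ is a Poisson transversal.
\end{proposition}

\begin{proof}
Choose a linear connection on $\nu$, and denote by $v^{\mathrm{ver}}\in\nu_{q(y)}$ the vertical part of $v\in T_y\nu$. Define a $1$-form on $\nu$ by $\lambda_y(v)=\frac12\sigma(y,v^{\mathrm{ver}})$. Along the zero section, $B=d\lambda$ has kernel $TM$ and restricts to $\sigma$ on the fibres. The claim follows from Lemma \ref{lem:thickening}.
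\end{proof}

\section{Vector bundles as coadjoint bundles}\label{sec:bundles}

To apply Proposition \ref{prop:coupling} inside a given manifold, we need the normal bundle to be a coadjoint bundle. We prove here that this is automatic once its rank is at least $n^2$.

\subsection{Preliminaries on the stable range}

Let $M$ be a connected manifold with the homotopy type of a CW complex of dimension at most $n$, for instance a connected $n$-manifold. Write $KO(M)$ for the Grothendieck ring of real vector bundles on $M$. We use the following facts \cite{Husemoller}.
\begin{enumerate}
\item[(S1)] Every vector bundle on $M$ is pulled back from a compact Grassmannian, and is a summand of a trivial bundle. Hence two real bundles have the same class in $KO(M)$ if and only if they become isomorphic after adding a trivial bundle.
\item[(S2)] A real bundle of rank at least $n$ is the sum of a bundle of rank $n$ and a trivial bundle. If $2k\geq n$, a complex bundle of rank at least $k$ is the sum of a complex bundle of rank $k$ and a trivial one.
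\item[(S3)] Two stably isomorphic real bundles of the same rank $d>n$ are isomorphic.
\end{enumerate}
By (S1) and (S2), every element of $KO(M)$ of virtual rank at least $n$ is the class of a vector bundle.

A real vector bundle is \defn{stably complex} if its sum with some trivial bundle admits a complex structure. If the sum of two bundles is trivial and one of them is stably complex, then so is the other, since complex bundles have complex complements. By (S2) and (S3),
\begin{equation}\label{eq:complex}
\text{a stably complex real bundle of even rank $2k>n$ admits a complex structure.}
\end{equation}

\subsection{The decomposition}

We begin with the equation in $K$-theory.

\begin{lemma}\label{lem:quadratic}
Let $\nu\to M$ be a real vector bundle of rank $d$, and let $\xi=[\nu]-d$. There is $z\in KO(M)$ of virtual rank zero with $z+z^2=\xi$.
\end{lemma}

\begin{proof}
On a connected finite complex, every class of virtual rank zero is nilpotent \cite{Atiyah}. By (S1), $\xi$ is the pullback of such a class, so it is nilpotent. The power series
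\[
Z(t)=\frac{\sqrt{1+4t}-1}{2}=\sum_{i\geq1}\frac{(-1)^{i-1}}{i}\binom{2i-2}{i-1}t^i=t-t^2+2t^3-5t^4+\cdots
\]
satisfies $Z+Z^2=t$. Its coefficients are Catalan numbers up to sign, hence integers. We may therefore take $z=Z(\xi)$.
\end{proof}

\begin{theorem}\label{thm:coadjoint}
Let $M$ be a manifold of dimension $n\geq2$ and $\nu\to M$ a real vector bundle of rank $d\geq n^2$. There are real vector bundles $E$ and $F$, of ranks $n$ and $n+1$, such that
\[
\nu\cong\wedge^2E\oplus\wedge^2F\oplus\R^{d-n^2}.
\]
In particular, $\nu\cong\ad^*P$ for a principal bundle $P$ with structure group
\[
K=O(n)\times O(n+1)\times(S^1)^{d-n^2}.
\]
\end{theorem}

\begin{proof}
We may work on each connected component separately. Let $z$ be given by Lemma \ref{lem:quadratic}, and choose vector bundles with
\[
[E]=n-z,\qquad[F]=n+1+z.
\]
Then $E\oplus F$ is stably trivial of rank $2n+1$, hence trivial by (S3). It follows that
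\[
\wedge^2E\oplus\wedge^2F\oplus(E\otimes F)\cong\wedge^2(E\oplus F)
\]
is trivial of rank $n(2n+1)$. Since
\[
[E\otimes F]=(n-z)(n+1+z)=n(n+1)-z-z^2,
\]
we obtain
\[
[\wedge^2E\oplus\wedge^2F]=n^2+z+z^2=[\nu]-(d-n^2).
\]
Thus $\nu$ and $\wedge^2E\oplus\wedge^2F\oplus\R^{d-n^2}$ are stably isomorphic. Their common rank is $d\geq n^2>n$, so they are isomorphic by (S3).

Choose metrics on $E$ and $F$, and let $P$ be the fibre product of their orthonormal frame bundles with the trivial $(S^1)^{d-n^2}$-bundle. The coadjoint representation of $O(m)$ is $\wedge^2\R^m$, and that of a torus is trivial. Hence $\ad^*P\cong\nu$.
\end{proof}

\begin{remark}
The linear term in $(m-z)(m'+z)$ is $(m-m')z$. Using two orthogonal groups of consecutive sizes makes its coefficient a unit, so that the equation can be solved integrally and without any hypothesis on the torsion of $KO(M)$.
\end{remark}

\section{Extension and embedding of Poisson manifolds}\label{sec:embedding}

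We now pass from the local models to global Poisson structures. For compact submanifolds, the Casimir function of Proposition \ref{prop:coupling} provides a cut-off. In the remaining cases, we use one or two additional coordinates.

\subsection{Compact submanifolds}

If $f$ is a Casimir function of a Poisson structure $\Pi$, then $f\Pi$ is Poisson. This is the usual way to truncate the linear Poisson structure of a compact Lie algebra (see, for example, \cite{CavalcantiMarcut}), and it applies equally to the coupling model.

\begin{proof}[Proof of Theorem \ref{thmB}]
By Theorem \ref{thm:coadjoint}, the normal bundle of $M$ in $X$ is a coadjoint bundle $\ad^*P$. The tubular neighbourhood theorem identifies $\ad^*P$ with an open subset of the given neighbourhood of $M$, in such a way that the zero section corresponds to $M$. Let $(U,\Pi)$ be given by Proposition \ref{prop:coupling}. Since $M$ is compact, $U$ contains the compact set $\{c\leq\varepsilon\}$ for some $\varepsilon>0$.

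Choose $\rho\in C^\infty(\R)$ with $\rho(0)=1$ and $\rho=0$ on $[\varepsilon,\infty)$. Then $\rho(c)\Pi$ is a Poisson structure with compact support in $U$, and it equals $\pi$ along $M$. Extend it by zero to $X$.
\end{proof}

\subsection{From open sets to Euclidean space}

If $M$ is not compact, the set $U$ need not contain any tube $\{c\leq\varepsilon\}$. In the model of Proposition \ref{prop:transversal}, there may be no nonconstant Casimir function at all. The next lemma deals with both situations.

\begin{lemma}\label{lem:open}
Let $\Pi$ be a Poisson structure on an open set $U\subset\R^m$. Then $(U,\Pi)$ embeds properly:
\begin{enumerate}
\item as a Poisson submanifold of a Poisson structure on $\R^{m+1}$;
\item as a Poisson transversal of a Poisson structure on $\R^{m+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use coordinates $(x,s)$ on $\R^m\times\R$, and consider the open set
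\[
X:=(U\times\R)\cup\bigl(\R^m\times(2,\infty)\bigr).
\]
We first show that $X$ is diffeomorphic to $\R^{m+1}$. Choose a complete Riemannian metric on $X$. The unit vector field $\partial_s/|\partial_s|$ is complete; denote its flow by $\Phi_\tau$. Each fibre of the projection $X\to\R^m$ is an interval containing $s=3$, and is a single orbit of this flow. Hence
\[
\R^m\times\R\longrightarrow X,\qquad(x,\tau)\longmapsto\Phi_\tau(x,3),
\]
is a bijective local diffeomorphism. Note also that $U\times\{0\}=X\cap\{s=0\}$ is closed in $X$.

Choose $\chi\in C^\infty(\R)$ with $\chi(s)=1$ for $s\leq0$ and $\chi(s)=0$ for $s\geq1$.

(1) The bivector $\chi(s-1)\Pi$ on $U\times\R$ is Poisson, since $s$ is a Casimir function. It vanishes for $s\geq2$, so it extends by zero to a Poisson structure $\Pi_1$ on $X$. The submanifold $U\times\{0\}$ is a Poisson submanifold with induced structure $\Pi$.

(2) On $X\times\R$, with last coordinate $t$, set
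\[
\Pi_2:=\Pi_1+\chi(s)\,\partial_s\wedge\partial_t.
\]
Where $s<1$, this is the product of $\Pi$ with a Poisson structure on the plane. Where $s>1$, it equals $\Pi_1$. Thus $[\Pi_2,\Pi_2]$ vanishes on a dense set, hence everywhere. Along the closed submanifold $U\times\{(0,0)\}$, we have $\Pi_2=\Pi+\partial_s\wedge\partial_t$, so this is a Poisson transversal with induced structure $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Since $n^2+n\geq2n+1$, Whitney's theorem gives an embedding $M\subset\R^{n^2+n}$. Its normal bundle has rank $n^2$, so it is a coadjoint bundle by Theorem \ref{thm:coadjoint}. By Proposition \ref{prop:coupling} and the tubular neighbourhood theorem, there is a Poisson structure on an open set $U\subset\R^{n^2+n}$ having $(M,\pi)$ as a Poisson submanifold. Being the zero section, $M$ is closed in $U$. Now apply Lemma \ref{lem:open}(1), and observe that a Poisson submanifold of a Poisson submanifold is a Poisson submanifold.
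\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
The normal bundle $\nu$ of a Poisson transversal is a symplectic vector bundle, so it admits a complex structure. If the ambient manifold is $\R^N$, then $TM\oplus\nu$ is trivial, and $M$ is stably complex.

Conversely, suppose that $M$ is stably complex. Choose $k$ with $2k\in\{n+1,n+2\}$, and embed $M$ in $\R^{n+2k}$. The normal bundle is stably complex of rank $2k>n$. By \eqref{eq:complex} it admits a complex structure, hence a symplectic one. Proposition \ref{prop:transversal} gives a Poisson structure on an open set $U\subset\R^{n+2k}$ in which $(M,\pi)$ is a closed Poisson transversal. Apply Lemma \ref{lem:open}(2). Along $M$, the resulting bivector on $\R^{n+2k+2}$ has the form $\pi+w+\partial_s\wedge\partial_t$, with $w$ nondegenerate on the normal bundle of $M$ in $U$. Thus $(M,\pi)$ is a properly embedded Poisson transversal, and $n+2k+2\leq2n+4$.
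\end{proof}

\subsection{Examples}

\begin{example}\
\begin{enumerate}
\item \emph{Symplectic leaves.} By Theorem \ref{thmA}, every connected symplectic manifold is a closed leaf of a Poisson structure on a Euclidean space. There is no condition on its periods or on its Chern classes.

\item \emph{Compact ambient manifolds.} A compact $n$-manifold embeds in a chart of any manifold of dimension $n^2+n$. By Theorem \ref{thmB}, every compact Poisson $n$-manifold is therefore a Poisson submanifold of a Poisson structure on the sphere $S^{n^2+n}$, and of a compactly supported one on $\R^{n^2+n}$.

\item \emph{Dirac manifolds.} Let $(C,L)$ be a Dirac manifold for which $L\cap TC$ has constant rank. By Cattaneo and Zambon \cite[Theorem 8.1]{CattaneoZambon}, a neighbourhood of the zero section of $(L\cap TC)^*$ carries a Poisson structure for which $C$ is coisotropic, with induced Dirac structure $L$. A coisotropic submanifold of a Poisson submanifold is coisotropic in the ambient manifold and inherits the same Dirac structure from it. By Theorem \ref{thmA}, $(C,L)$ is a properly embedded coisotropic submanifold of a Poisson structure on a Euclidean space.
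\end{enumerate}
\end{example}

\section{Lower bounds for the embedding dimension}\label{sec:lower}

It remains to prove Theorem \ref{thmC}. We first turn a nonzero Pontryagin number on a sphere into a bound on the codimension, and then construct symplectic manifolds to which this bound applies.

\subsection{Preliminaries on compact Lie groups}

For a compact connected Lie group $K$, the group $\pi_{2i-1}(K)\otimes\Q$ is nonzero if and only if $i$ is the degree of one of the basic invariant polynomials on $\kk$ \cite{MimuraToda}. A torus contributes only the degree $1$. For the classical simple groups, the degrees and dimensions are as follows:
\[
\begin{array}{c|c|c}
\text{group}&\text{degrees}&\text{dimension}\\\hline
SU(r)&2,3,\dots,r&r^2-1\\
SO(2r+1),\ Sp(r)&2,4,\dots,2r&r(2r+1)\\
SO(2r)&2,4,\dots,2r-2,\ r&r(2r-1).
\end{array}
\]
All degrees of the exceptional groups are at most $30$.

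\begin{lemma}\label{lem:groups}
Let $j\geq16$. If $K$ is a compact connected Lie group with $\pi_{4j-1}(K)\otimes\Q\neq0$, then $\dim K\geq j(2j+1)$.
\end{lemma}

\begin{proof}
Some simple factor of $K$ has a basic invariant of degree $2j\geq32$, so it is classical. By the table, $r\geq2j$ in the first row, $r\geq j$ in the second, and $r\geq j+1$ in the third. In each case the dimension is at least $j(2j+1)$.
\end{proof}

\subsection{Holonomy and codimension}

The linear holonomy of a symplectic leaf along contractible loops consists of inner automorphisms of the isotropy Lie algebra; see Ginzburg--Golubev \cite{GinzburgGolubev} and Fernandes \cite{Fernandes}. We rederive the form of this fact that we need.

\begin{proposition}\label{prop:holonomy}
Let $S$ be a symplectic manifold embedded as a Poisson submanifold of codimension $d$ in $(\R^N,\Pi)$. Suppose that $j\geq16$ and that there is a smooth map $f\colon S^{4j}\to S$ with $p_j(f^*TS)\neq0$. Then $d\geq j(2j+1)$.
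\end{proposition}

\begin{proof}
The cotangent Lie algebroid of $\Pi$ restricts to a Lie algebroid $A=T^*\R^N|_S$ over $S$. Since the induced Poisson structure on $S$ is nondegenerate, the anchor fits in an exact sequence
\[
0\longrightarrow\nu^*\longrightarrow A\longrightarrow TS\longrightarrow0,
\]
where $\nu^*$ is the conormal bundle. In particular, $\nu^*$ is a bundle of Lie algebras of dimension $d$. Choose a splitting $\sigma\colon TS\to A$, and define a connection on $\nu^*$ by $\nabla_u\alpha=[\sigma u,\alpha]$. By the Jacobi identity, $\nabla$ preserves the fibrewise bracket, and its curvature is
\begin{equation}\label{eq:curvature}
R(u,v)=\ad\bigl([\sigma u,\sigma v]-\sigma[u,v]\bigr),
\qquad[\sigma u,\sigma v]-\sigma[u,v]\in\Gamma(\nu^*).
\end{equation}

Let $\g$ be a fibre of $f^*\nu^*$, and let $H\subset GL(\g)$ be the holonomy group of $f^*\nabla$. It is a connected Lie group, since $S^{4j}$ is simply connected. By the Ambrose--Singer theorem \cite{AmbroseSinger}, its Lie algebra is spanned by the parallel transports of the curvature endomorphisms. These are inner derivations of $\g$, by \eqref{eq:curvature} and because parallel transport preserves brackets. Hence
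\[
\dim H\leq\dim\ad(\g)\leq d.
\]

The structure group of $f^*\nu^*$ reduces to $H$, and then to a maximal compact subgroup $K$ of $H$, which is connected. The clutching class of $f^*\nu^*$ therefore comes from $\pi_{4j-1}(K)$. On the other hand, $TS\oplus\nu$ is trivial, so
\[
p_j(f^*\nu^*)=-p_j(f^*TS)\neq0\quad\text{in }H^{4j}(S^{4j};\Z)\cong\Z.
\]
Since $p_j$ is additive on clutching classes, $\pi_{4j-1}(K)$ contains an element of infinite order. Lemma \ref{lem:groups} now gives $j(2j+1)\leq\dim K\leq d$.
\end{proof}

\subsection{Construction of the examples}

The compact examples are linear sections of Grassmannians.

\begin{lemma}\label{lem:projective}
For every $j\geq1$, there are a complex projective manifold $S$ of real dimension $8j$ and a smooth map $f\colon S^{4j}\to S$ with $p_j(f^*TS)\neq0$.
\end{lemma}

\begin{proof}
Let $G=\Gr_{2j}(\C^{4j+1})$, with tautological subbundle $\mathcal S$ and quotient bundle $\mathcal Q$. The Stiefel manifold over $G$ is $(4j+2)$-connected, so $\pi_{4j}(G)\cong\pi_{4j-1}(U(2j))$. By Bott periodicity, there is a map $g\colon S^{4j}\to G$ with $x:=\ch_{2j}(g^*\mathcal S)\neq0$. Since $2j$ is even, $\ch(g^*\mathcal S^*)=2j+x$. From $TG=\mathcal S^*\otimes\mathcal Q$, we get
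\[
\ch(g^*TG)=(2j+x)(2j+1-x)=2j(2j+1)+x.
\]

The complex dimension of $G$ is $2j(2j+1)>4j$. Take successive smooth hyperplane sections in the Pl\"ucker embedding, until reaching a manifold $S$ of complex dimension $4j$. By the Lefschetz hyperplane theorem \cite[\S7]{Milnor}, the map $\pi_{4j}(S)\to\pi_{4j}(G)$ is surjective, so $g$ is homotopic to a smooth map $f\colon S^{4j}\to S$. The normal bundle of $S$ in $G$ is a sum of complex line bundles, whose pullbacks to $S^{4j}$ are trivial. Hence $\ch_{2j}(f^*TS)=x\neq0$. For a complex bundle on $S^{4j}$, the class $p_j$ of the underlying real bundle is a nonzero multiple of $\ch_{2j}$, which proves the claim.
\end{proof}

Without compactness, the dimension can be almost halved.

\begin{lemma}\label{lem:openexample}
For every $j\geq2$, there are a symplectic manifold $S$ of dimension $4j+4$ and a smooth homotopy equivalence $f\colon S^{4j}\to S$ with $p_j(f^*TS)\neq0$.
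\end{lemma}

\begin{proof}
By Kervaire and Milnor \cite[\S7]{KervaireMilnor}, there is a closed oriented $(2j-1)$-connected manifold $Y$ of dimension $4j$, parallelizable outside a point, with nonzero signature. Its Pontryagin classes below the top degree vanish, so $\langle p_j(TY),[Y]\rangle\neq0$ by the signature theorem.

We first remove the middle homology. The group $H_{2j}(Y)$ is free, and its elements are spherical by the Hurewicz theorem. By general position, a basis of $H_{2j}(Y\times D^4)$ is represented by disjoint embedded $2j$-spheres in the boundary $Y\times S^3$. Their normal bundles are stably trivial, since $Y$ is parallelizable outside a point, and have rank $2j+3$. They are therefore trivial. Attach handles of index $2j+1$ along these spheres, and let $W(Y)$ be the interior of the resulting manifold.

The manifold $W(Y)$ is simply connected of dimension $4j+4$. The handles kill $H_{2j}$ and create no new homology, so $W(Y)$ has the homology of $S^{4j}$, with $H_{4j}$ generated by $[Y]$. By the Hurewicz and Whitehead theorems, there is a smooth homotopy equivalence $f_Y\colon S^{4j}\to W(Y)$ representing $[Y]$. Since $Y$ has trivial normal bundle in $W(Y)$,
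\begin{equation}\label{eq:pontryagin}
\langle p_j(f_Y^*TW(Y)),[S^{4j}]\rangle=\langle p_j(TY),[Y]\rangle\neq0.
\end{equation}

Now set $S=W(Y\#Y)$ and $f=f_{Y\#Y}$. The homomorphism $p_j$ is injective on $\widetilde{KO}(S^{4j})\cong\Z$. By \eqref{eq:pontryagin}, the stable class of $f^*TS$ is thus twice that of $f_Y^*TW(Y)$. Twice any real bundle underlies its complexification, so $TS$ is stably complex. Since $S\simeq S^{4j}$ and $TS$ has rank $4j+4$, it admits a complex structure by \eqref{eq:complex}. By Gromov's theorem \cite{Gromov}, every connected noncompact almost complex manifold admits a symplectic form.
\end{proof}

Proposition \ref{prop:holonomy}, applied to the manifolds of Lemmas \ref{lem:projective} and \ref{lem:openexample}, proves Theorem \ref{thmC}.

\begin{corollary}
The inequalities \eqref{eq:bounds} hold.
\end{corollary}

\begin{proof}
The upper bounds follow from Theorems \ref{thmA} and \ref{thmB}. For the lower bounds, take $j=\lfloor n/4\rfloor-1$ in Lemma \ref{lem:openexample} and $j=\lfloor n/8\rfloor$ in Lemma \ref{lem:projective}. Both values are at least $16$ when $n\geq128$. In each case, multiply $S$ by a torus with the zero Poisson structure to reach dimension $n$. The product contains $S$ as a Poisson submanifold, so any Poisson $\R^N$ containing it satisfies $N\geq2j^2$. Finally, $j\geq(n-7)/4$ in the first case and $j\geq(n-7)/8$ in the second.
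\end{proof}

\begin{remark}
The hypothesis $j\geq16$ serves only to exclude the exceptional groups. Lemma \ref{lem:groups} also holds for $j=4$, because $G_2$ has no basic invariant of degree $8$ and the other exceptional groups have dimension at least $52$. Hence there is a symplectic manifold of dimension $20$ which is not a Poisson submanifold of any Poisson structure on $\R^{55}$. By Theorem \ref{thmD}, the same manifold is a Poisson transversal in $\R^{44}$.
\end{remark}

\end{document}
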